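\documentclass{article}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[colorlinks,linkcolor=blue,citecolor=red]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{mydef}{Definition}[section]
\newtheorem{rmk}{Remark}[section]
\newtheorem{cond}{Assumption}
\def\R{\mathbb{R}}
\def\bu{\boldsymbol{u}}
\def\dv{\operatorname{div}}
\def\Dv{\operatorname{Div}}
\def\pt{\partial_t}
\def\pr{\partial_r}
\def\tJ{\tilde J}
\def\cL{\mathcal{L}}
\def\cM{\mathcal{M}}
\def\PP{\mathbb{P}}
\def\one{\mathbf{1}}

\title{Finite Time Collapse and Dispersal for the 3D Spherically Symmetric Compressible Navier-Stokes-Poisson Equations below the Energy Critical Exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}
We study radially symmetric gaseous stars governed by the gravitational Navier-Stokes-Poisson equations with constant viscosity and pressure $K\rho^\gamma$, $\gamma\in(1,\frac65)$. We prove that every solution of negative energy breaks down by a time which depends on the data only through the mass and the energy, and that every global solution disperses. There is no restriction on the size or shape of the data, and solutions may be singular at the center. The breakdown is gravitational: for the usual approximate solutions, a definite amount of gravitational energy concentrates at the origin. The collapse theorem needs the polytropic law only at high density. It therefore applies to arbitrarily small perturbations of the mass critical Lane-Emden stars, provided the exponent drops below $\frac65$ at some density, however large. The main ingredient is a rigidity theorem which says that a highly supersonic radial flow must either concentrate or dissipate.
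\end{abstract}
\tableofcontents

\section{Introduction}
A self-gravitating viscous gas in $\R^3$, with density $\rho\ge0$, velocity $\bu$ and potential $\varPhi$, obeys the Navier-Stokes-Poisson equations
\begin{equation}\label{nsp}
\begin{cases}
\pt\rho+\dv(\rho\bu)=0,\\
\pt(\rho\bu)+\dv(\rho\bu\otimes\bu)+\nabla p(\rho)=\varepsilon\Delta\bu+(\eta+\frac13\varepsilon)\nabla\dv\bu-\rho\nabla\varPhi,\\
\Delta\varPhi=4\pi\rho.
\end{cases}
\end{equation}
The shear and bulk viscosities $\varepsilon,\eta\ge0$ are constants, not both zero. Without them (\ref{nsp}) is the Euler-Poisson system. The basic pressure law is $p=K\rho^\gamma$.

The steady states of finite mass are the Lane-Emden stars. They exist only for $\gamma\ge\frac65$, which is the energy critical exponent. For the viscous problem, Luo, Xin and Zeng \cite{LXZ} proved their asymptotic stability when $\frac43<\gamma<2$, and Jang and Tice \cite{JT} proved their instability when $\frac65<\gamma<\frac43$. Below the mass critical exponent $\frac43$ one expects two outcomes, expansion and collapse.

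Expansion is by now well studied. For $\frac65<\gamma\le\frac43$, global radial weak solutions of small mass were constructed by Kong and Li \cite{KL} for (\ref{nsp}), and by Chen, He, Wang and Yuan \cite{CHWY} for the Euler-Poisson system. Cheng, Cheng and Lin \cite{CCL} found an invariant set of expanding Euler-Poisson data which reaches up to the Lane-Emden stars, and Cao \cite{Cao} treated this set for (\ref{nsp}). In all these works the internal energy dominates the gravitational energy, so the total energy is positive.

Collapse is known mainly through the construction of particular solutions of the Euler-Poisson system. Examples are the homologous solutions of Goldreich and Weber \cite{GW}, the dust-like solutions of Guo, Had\v zi\'c and Jang \cite{GHJ}, the self-similar solutions of Guo, Had\v zi\'c, Jang and Schrecker \cite{GHJS}, perturbations of the isothermal Larson-Penston solution \cite{GHJS2}, and the collapsing white dwarfs of Chen and Lin \cite{CL}. See also the discussion in \cite{LW}. For (\ref{nsp}) there are nonexistence theorems \cite{Chae,DZW,YJL}, derived from integral identities under further hypotheses on the data and the solution. Smooth viscous flows can also implode with finite energy and no gravity \cite{MRRS}, so loss of smoothness is not by itself a sign of gravitational collapse.

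The natural question is whether negative energy alone forces collapse, as it forces blow-up in Glassey's theorem for the nonlinear Schr\"odinger equation \cite{Gl}. There are two obstacles. In three dimensions the kinetic energy enters the virial identity with the wrong sign, so this identity allows a star to be supported by its own oscillations. Viscosity damps them, but for a mass $m$ of radius $r$ the viscous time is of order $m/r$, which grows as the star contracts. A direct use of the viscous term therefore cannot give a finite time. One has to show that the flow dissipates much faster, as it does when it forms shocks.

We prove such an estimate and answer the question for $\gamma\in(1,\frac65)$, and for a class of pressure laws which agree with $K\rho^\gamma$ only at high density. To our knowledge this is the first finite time collapse theorem for three-dimensional stars with constant viscosity whose only hypothesis on the radial data is the sign of the energy. We also determine the fate of all global solutions. The pure power laws with $\frac65\le\gamma\le\frac43$ are not covered; see Remark \ref{rmk:range}.

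\section{Formulation and main results}
Let $r=|\boldsymbol x|$, $\rho=\rho(r,t)$ and $\bu=u(r,t)\boldsymbol x/r$. After multiplying the density, the pressure and the viscosities by $4\pi$, we have $\Delta\varPhi=\rho$. Put $\nu=\eta+\frac43\varepsilon>0$ and
\[
m(r,t)=\int_0^r\rho s^2ds,\qquad \dv u=\pr u+\frac{2u}r,\qquad \sigma=p(\rho)-\nu\dv u.
\]
Then (\ref{nsp}) becomes
\begin{equation}\label{rad}
\begin{cases}
\pt m+r^2\rho u=0,\\
\pt(r^2\rho u)+\pr(r^2\rho u^2)+r^2\pr\sigma=-\rho m.
\end{cases}
\end{equation}
With $e(\rho)=\int_0^\rho p(s)s^{-2}ds$, the internal, gravitational and total energies and the dissipation rate are
\begin{gather*}
U=\int_0^\infty\rho e(\rho)r^2dr,\qquad W=\frac12\int_0^\infty\frac{m^2}{r^2}dr,\qquad E=\frac12\int_0^\infty\rho u^2r^2dr+U-W,\\
D=\nu\int_0^\infty\Big((\pr u)^2+\frac{2u^2}{r^2}\Big)r^2dr.
\end{gather*}

\begin{mydef}[solutions]\label{def}
A pair $(\rho,u)$ with $\rho\ge0$ is a solution on $[0,T)$ with mass $M>0$ and initial energy $E_0$ if:
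\begin{enumerate}
\item[(i)] $m$ is continuous, $m(\infty,t)=M$, and (\ref{rad}) holds in distributions on $\{r>0,\ 0<t<T\}$;
\item[(ii)] $W$ is bounded on $(0,T')$ for every $T'<T$, and $E(t)+\int_0^tD\le E_0$ for a.e.\ $t$;
\item[(iii)] $\rho\in L^\infty_{loc}$ and $\pr\sigma\in\sqrt\rho\,L^2_{loc}$ on $\{r>0,\ 0<t<T\}$.
\end{enumerate}
A solution with a core of radius $\xi>0$ is defined in the same way, except that $\rho=u=0$ for $r<\xi$, and $r>0$ is replaced by $r>\xi$ in (i) and (iii).
\end{mydef}

\begin{rmk}
The definition allows vacuum and requires no regularity at the center beyond (ii). It includes strong solutions of the Cauchy problem with finite mass and energy. It also includes strong solutions of the free boundary problem in \cite{KL,Cao}, where $\sigma=0$ at the surface $r=a(t)$. Indeed, extend such a solution by $\rho=0$ and $u=a^2a'/r^2$. Then $\sigma=0$ outside the star and $D=\nu\int_0^a(\dv u)^2r^2dr$. The approximate solutions from which weak solutions are built in \cite{Cao} are solutions with a core.
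\end{rmk}

We use two conditions on the pressure.
\begin{cond}\label{A1}
$p\in C^1([0,\infty))$ is strictly increasing, $p(0)=0$, $e(1)<\infty$, and $p(\rho)-K\rho^\gamma$ is bounded for some $K>0$ and $\gamma\in(1,\frac65)$.
\end{cond}
\begin{cond}\label{A2}
$\rho^{-4/3}p(\rho)$ is nonincreasing.
\end{cond}
Both hold for $p=K\rho^\gamma$ with $\gamma\in(1,\frac65)$. They also hold if the exponent $\rho p'/p$ equals some $\gamma_0\in[\frac65,\frac43]$ up to a given density, then decreases, and is eventually equal to $\gamma$.

\begin{theorem}[Finite time collapse]\label{T1}
Suppose Assumptions \ref{A1} and \ref{A2} hold, and let $M>0$, $E_0<0$. There is $T_*=T_*(p,\nu,M,E_0)<\infty$ such that no solution with mass $M$ and initial energy $E_0$ exists on $[0,T_*)$.

Moreover, for every $\delta>0$ there is $\xi_0>0$ such that every solution on $[0,T_*)$ with this mass and initial energy and with a core of radius $\xi<\xi_0$ satisfies
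\begin{equation}\label{conc}
\sup_{0<t<T_*}\frac12\int_0^\delta\frac{m^2(r,t)}{r^2}dr>\frac{|E_0|}2.
\end{equation}
\end{theorem}

The second statement identifies the breakdown. When the center is regularized, gravitational energy of size at least $|E_0|/2$ concentrates there before time $T_*$.

\begin{theorem}[Dispersal of global solutions]\label{T2}
Under Assumption \ref{A1}, every solution on $[0,T)$, $T\le\infty$, satisfies
\begin{equation}\label{univ}
\int_0^tD\,ds\le C\Big(1+E_0^++\frac1{T-t}\Big),\qquad 0<t<T,
\end{equation}
where $C=C(p,\nu,M)$ and $E_0^+=\max\{E_0,0\}$. If $p=K\rho^\gamma$ with $\gamma\in(1,\frac65)$ and $T=\infty$, then $E_0>0$ and
\[
\lim_{t\to\infty}\int_t^{t+1}W\,ds=0,\qquad\lim_{t\to\infty}m(R,t)=0\quad\text{for every }R>0.
\]
\end{theorem}

Thus a polytrope with $\gamma<\frac65$ can neither oscillate forever nor collapse in infinite time.

\begin{cor}\label{corLE}
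Let $\rho_\mu$ be a Lane-Emden star for the pressure $\rho^{4/3}$, with central density $\mu$. Let $p$ satisfy Assumptions \ref{A1} and \ref{A2}, with $p=\rho^{4/3}$ on $[0,\mu']$ for some $\mu'>\mu$. Then $(\rho_\mu,0)$ is a steady solution, while Theorem \ref{T1} applies to the data $((1+\delta)\rho_\mu,0)$ for every $\delta>0$.
\end{cor}
Indeed, $U=W$ for $\rho_\mu$, and the perturbation multiplies $W$ by $(1+\delta)^2$ and $U$ by at most $(1+\delta)^{4/3}$.

The proofs rest on Lemma \ref{morrey}, which bounds $m^2/r^{1+\epsilon}$ by maximal functions of the energy and of the dissipation. If this bound fails, rescaling produces flows whose pressure, viscosity and dissipation tend to zero, and whose mass never concentrates at the origin. Theorem \ref{rigid} says that there are no such flows. In the kinetic formulation their limit solves a collisionless equation, whose orbits fall into the origin. To get there without concentrating, they must cross one another. Compensated compactness shows that they can cross only when a whole connected layer shrinks to a single radius, and this leads to a contradiction.

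\begin{rmk}\label{rmk:range}
The condition $\gamma<\frac65$ ensures that pressure is negligible wherever a definite amount of gravitational energy sits in a small ball; see (\ref{scal}). For $\gamma\ge\frac65$ this fails, and so does the second part of Theorem \ref{T2}, because of the Lane-Emden stars. We do not know whether Theorem \ref{T1} holds for $p=K\rho^\gamma$ with $\frac65\le\gamma\le\frac43$. Our proof gives neither an explicit $T_*$ nor a blow-up profile.
\end{rmk}

Section \ref{S3} states the rigidity theorem and recalls the kinetic formulation. Section \ref{S4} proves the rigidity theorem. Section \ref{S5} deduces Theorems \ref{T1} and \ref{T2}. The Appendix lists the standard tools we use.

\section{Rigidity and the kinetic formulation}\label{S3}
Write $\dot h=\pt h+u\pr h$, $d=\dv u$ and $\Omega=\{(t,r):t\in\R,\ r>0\}$. In this section and the next we consider the rescaled system
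\begin{equation}\label{resc}
\begin{gathered}
\dot\rho=-\rho d,\qquad\rho\dot u+\pr\sigma=-\rho g,\qquad g=Gm/r^2,\\
\sigma=p+\varpi-\nu d,\qquad p=\kappa\rho^\gamma,\qquad0\le\varpi\le\nu.
\end{gathered}
\end{equation}
Here $\kappa,\nu,G$ are positive constants, and the function $\varpi$ accounts for the non-polytropic part of the pressure. Put $H(t)=\int(\rho u^2+p)r^2dr$.

Condition (iii) and $D\in L^1_{loc}$ give $\sigma\in L^2_tH^1_r$, and hence $u\in L^2_tW^{1,\infty}_r$, locally. So the flow of $u$ is locally bi-Lipschitz, and $u$ is absolutely continuous along almost every particle path with respect to mass. This justifies the chain rules below.

\begin{theorem}[Rigidity]\label{rigid}
Let $\gamma\in(1,\frac65)$ and $b\in(0,\frac12)$. There is no sequence of solutions of (\ref{resc}) with $G=1$ on $\{|t|<L_n,\ r>\xi_n\}$, in the sense of (i) and (iii), such that $L_n\to\infty$, $\xi_n\to0$, $\nu_n\to0$ and
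\begin{gather}
\nu_n^{1-b}\le\kappa_n\le\nu_n^b,\qquad\int D_n\,dt\le\nu_n^b,\qquad\int H_n^2\,dt\le\nu_n^{-o(1)},\label{hyp1}\\
m_n(1,0)=1,\qquad m_n(r,t)\le6\max\{r^{1/8},r^3\}.\label{hyp2}
\end{gather}
\end{theorem}

We use the kinetic formulation of Lions, Perthame and Tadmor \cite{LPT}. Let $\theta=\frac{\gamma-1}2$ and $\lambda=\frac{3-\gamma}{2(\gamma-1)}$, and let $\chi(s)=C_\lambda(1-s^2)_+^\lambda$ have integral one. To a pressure $P$ associate
\[
\varrho(P)=(P/\kappa)^{1/\gamma},\qquad c(P)=\theta^{-1}\sqrt{\gamma P/\varrho(P)}.
\]
Thus $c(P)$ is a constant multiple of $P^{\theta/\gamma}$. Write $c=c(p)$ and
\[
f(t,r,v)=\frac{r^2\rho}c\,\chi\Big(\frac{v-u}c\Big),\qquad\cL=\pt+v\pr-g\partial_v,
\]
with $f=0$ in vacuum. A smooth function $\psi(t,r,v)$ is \emph{admissible} if $\partial_v\psi=0$ for large $|v|$, locally uniformly in $(t,r)$. Its current is
\[
J_\psi=(J_\psi^0,J_\psi^1)=\int\big(1,\ u+\theta(v-u)\big)\psi f\,dv.
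\]
Note that $J^1_\psi=\int v\psi f\,dv+O(\rho c)$ locally. For fields on $\Omega$ put $\Dv J=\pt J^0+\pr J^1$ and $I\wedge J=I^1J^0-I^0J^1$. Then
\begin{equation}\label{wedge}
J_{\psi_1}\wedge J_{\psi_2}=\theta\iint(v-v')\psi_1(v)\psi_2(v')f(v)f(v')\,dv\,dv'.
\end{equation}

\section{Proof of the rigidity theorem}\label{S4}
Suppose that such a sequence exists. We pass to subsequences freely and often drop the index $n$.

We first choose the unit of time. By (\ref{hyp2}) there are $\bar r,\bar m>0$ such that the mass in $|r-\bar r|\le\bar r/200$ at time $0$ is at least $2\bar m$. Let $0\le\phi\le1$ be a cutoff equal to one there and supported in $\bar A=\{|r-\bar r|\le\bar r/100\}$. Let $T_n$ be the largest number in $(0,1]$ with
\[
\mathcal F_n:=\|\phi'\|_\infty\int_{-T_n}^{T_n}\int_{\bar A}\rho|u|r^2dr\,dt\le\bar m.
\]
If $T_n<1$, then $\bar m=\mathcal F_n\le CT_n^{3/4}\nu^{-o(1)}$. So in all cases $T_n\ge\nu^{o(1)}$. Take $T_n$ as the unit of time. This replaces $(\kappa,\nu,G)$ by $(T_n^2\kappa,T_n\nu,T_n^2)$, and (\ref{hyp1}) survives with a smaller $b$. Hence we may assume that $G_n\le1$ and
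\begin{equation}\label{norm}
\int_{\bar A}\rho r^2dr\ge\bar m\ \text{ for }|t|\le1,\qquad\text{and either }G_n\equiv1\text{ or }\mathcal F_n\equiv\bar m,
\end{equation}
where $\mathcal F_n\le\bar m$ is now an integral over $|t|\le1$.

\subsection{A priori estimates}
In this subsection all norms are taken on a fixed compact rectangle in $\Omega$, and $n$ is large. By (\ref{hyp2}), $m$ and $g$ are uniformly bounded there.

\subsubsection{Higher integrability of the density}
\begin{lem}\label{bony}
We have $\|\rho\|_{L^2}\le\nu^{-1/2}$, $\|p\|_{L^1}\le\nu^{b/3}$, $\|p\|_{L^\infty_tL^1_r}\le\nu^{-1}$ and $\|\rho c\|_{L^1}\to0$.
\end{lem}
\begin{proof}
Let $\varphi\in C_c^\infty(\Omega)$, $\varphi\ge0$. Apply Lemma \ref{inter} to $I=\varphi r^2(\rho u,\rho u^2+\sigma)$ and $J=\varphi r^2(\rho,\rho u)$. This gives
\[
\iint\varphi^2r^4\rho\sigma\le C\int\big(1+H+\nu\|d\|_{L^1_r}\big)dt\le\nu^{-o(1)}.
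\]
Since $\nu\rho|d|\le\nu(1+\rho^{\gamma+1})+\nu d^2$ and $\nu\ll\kappa$, we obtain $\kappa\iint\varphi^2\rho^{\gamma+1}\le\nu^{-o(1)}$. The first two bounds follow from (\ref{hyp1}) and H\"older's inequality. The last follows from $\rho c=C\sqrt{\rho p}$.

The function $\mathcal E=\frac12\rho u^2+\frac p{\gamma-1}$ satisfies $\pt\mathcal E+\dv((\mathcal E+\sigma)u)=(\varpi-\nu d)d-\rho gu$. With $k=1+\|u\|_{H^1_r}$ we get $\frac d{dt}\int\varphi\mathcal Er^2dr\le Ck(1+H)+C\nu k^2$. The time integral of the right side is at most $\nu^{-1/2-o(1)}$. This proves the third bound.
\end{proof}

\subsubsection{A regularized pressure}
The entropy production of a viscous flow contains $\pr\rho$. Chen and Perepelitsa \cite{CP} control this derivative by the estimate of Kanel' and Bresch-Desjardins \cite{Ka,BD}, which needs a bound at the initial time. We have no such bound. We therefore run that estimate on an auxiliary pressure, which is driven by the true stress $\sigma$ and is repeatedly restarted from a constant.

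\begin{lem}\label{ghost}
There is a positive function $P\ge p$ on the rectangle such that
\[
\nu^{-1}\|P-p\|_{L^2}^2+\nu\|\pr c(P)\|_{L^2}^2+\|\dot P+\gamma Pd\|_{L^1}\to0.
\]
\end{lem}
\begin{proof}
\emph{Step 1: construction on short intervals.} Let $0\le\zeta(r)\le1$ be a cutoff equal to one on the rectangle and supported in a compact interval $A\subset(0,\infty)$. Put $k(t)=1+C_0\|u(t)\|_{H^1(A)}$, with $C_0$ so large that $|u\zeta'|+|u|/r\le k/2$ on $A$. Starting one unit of time before the rectangle, define $t_i$ by $\int_{t_i}^{t_{i+1}}k=\frac14$ until the rectangle is covered. Let $h_i=t_{i+1}-t_i\le\frac14$ and
\[
\epsilon_i=\int_{t_i}^{t_{i+4}}\big(\nu k^2+\|p\|_{L^1(A)}+\nu\|\rho\|_{L^2(A)}\big)dt.
\]
By the Cauchy-Schwarz inequality, (\ref{hyp1}) and Lemma \ref{bony},
\begin{equation}\label{epsi}
\nu/h_i+\nu/h_{i+1}\le16\epsilon_i,\qquad\sum_i\epsilon_i\le C\nu^{b/3}.
\end{equation}

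Fix $i$. For $t\ge t_i$ set
\[
\tau=t-t_i+\tau_0,\quad\beta=\frac{4\nu}\tau,\quad\vartheta=\min\Big\{\frac\tau{h_i},1\Big\},\quad z=\Big(\zeta-\int_{t_i}^tk\Big)_+,\quad w=\vartheta z,
\]
where $\tau_0\in(0,h_i]$ is so small that $\beta(t_i)\ge\sup_Ap(t_i)$. On $\{z>0\}$ we have $-\frac32k\le\dot z\le-\frac12k$, so backward particle paths stay in this set. Also $z=0$ for $t\ge t_{i+4}$. On $\{z>0\}$ solve
\[
\nu\dot P=\gamma P(\sigma-P)+\gamma\beta^2,\qquad P(t_i)=\beta(t_i).
\]
Since $\nu\dot p\le\gamma p(\sigma-p)$, the solution is positive and $\delta:=P-p\ge0$. Put $B=\beta^2/P$.

\emph{Step 2: distance to $p$.} As $\sigma-P=\varpi-\delta-\nu d$, we have
\begin{equation}\label{Pdot}
\dot P+\gamma Pd=\dot\delta+\gamma\delta d=\frac\gamma\nu(P\varpi-P\delta+\beta^2).
\end{equation}
Using $B\delta\le\beta^2$ and $\beta'\le0$, we get $\dot B\le\gamma Bd+\frac\gamma\nu(\beta^2-B^2)$. Hence
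\[
\dot\delta+\dot B+\frac\gamma\nu(P\delta+B^2)\le\gamma(\delta+B)(|d|+1)+\gamma p+\frac{2\gamma}\nu\beta^2.
\]
Multiply by $w^2r^2$ and integrate. We have $\dot w\le w/\tau$, $\delta^2\le P\delta$ and $\int\vartheta^2\tau^{-2}dt\le2/h_i$, and the initial term is at most $C\nu/h_i$. Young's inequality gives
\begin{equation}\label{G1}
\sup_t\int w^2(\delta+B)\,dr+\frac1\nu\iint w^2(P\delta+B^2+\beta^2)\le C\epsilon_i.
\end{equation}
Since $\beta\ge\nu$, this and Lemma \ref{bony} give $\int w^2(P+P^{-1})dr\le C\nu^{-2}$. Now
\[
|\log P|\le\log\big(\mathrm e+w^2(P+P^{-1})\big)+2|\log w|,
\]
and $\log^2(\mathrm e+x)$ is concave on $x\ge0$. So
\begin{equation}\label{log}
\|w\log P\|_{L^\infty_tL^2_r}\le C|\log\nu|.
\end{equation}

\emph{Step 3: the gradient.} Differentiate $\frac\nu\gamma\dot P/P=\sigma-P+B$ in $r$. The result is a linear equation along particle paths, with zero initial value and with source $\pr\sigma\in\sqrt\rho L^2$. Therefore $\frac\nu\gamma\pr\log P=\rho y$, where $\sqrt\rho\,y\in L^\infty_tL^2_r$, $y(t_i)=0$, and
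\[
\rho\dot y=\pr(\sigma-P+B)+\frac{2u}r\rho y,\qquad\pr(P-B)=\frac\gamma\nu(P+B)\rho y.
\]
Together with the momentum equation this gives
\[
\rho\Big(\frac{y^2}2+uy\Big)^{\textstyle\cdot}+\frac\gamma\nu(P+B)\rho y^2=\frac{2u}r\rho y^2+u\,\pr(\sigma-P+B)+\Big(\frac{2u^2}r-g\Big)\rho y.
\]
Multiply by $w^4$ and integrate with respect to $r^2dr\,dt$. There are no boundary terms, and we obtain
\begin{align*}
\frac\gamma\nu\iint w^4(P+B)\rho y^2={}&\iint\Big(2w^3\dot w+\frac{2u}rw^4\Big)\rho y^2\\
&-\iint(\sigma-P+B)\dv(w^4u)-\frac\nu\gamma\iint\log P\,\dv Z,
\end{align*}
where $Z=4w^3\dot wu+w^4(2u^2/r-g)$.

The bracket in the first term is at most $2w^4/\tau=\beta w^4/(2\nu)$. Since $P+B\ge2\beta$, this term is absorbed by the left side. The second term is at most $C\epsilon_i$ by (\ref{G1}). For the third, $\dv g=G\rho$ gives
\[
|\dv Z|\le Cw\big((k+\vartheta')(|u|+|\pr u|)+1+\rho\big).
\]
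So this term is at most $C\epsilon_i|\log\nu|$, by (\ref{log}) and (\ref{epsi}). Finally $\varrho(P)\ge\rho$, so $\nu|\pr c(P)|^2\le\frac\gamma\nu P\rho y^2$. Thus
\begin{equation}\label{G2}
\nu\iint w^4|\pr c(P)|^2\le C\epsilon_i|\log\nu|.
\end{equation}

\emph{Step 4: gluing.} Restore the index $i$. Let
\[
\Theta_i=\min\{1,(t-t_i)_+/h_i\}^{2\gamma/\theta},\qquad\omega_i=\Theta_i-\Theta_{i+1},\qquad P=\sum_i\omega_iP_i.
\]
The $\omega_i$ form a partition of unity, and $\omega_i$ is supported in $[t_i,t_{i+2}]$. At these times $z_i\ge\frac12$ on the rectangle. Hence $\omega_i\le\omega_i^{\theta/\gamma}\le4w_i^2$, and $|\omega_i'|\le Cw_i/h_j$ on $[t_j,t_{j+1}]$ for $j=i,i+1$. We have
\begin{gather*}
P-p=\sum\omega_i\delta_i,\qquad|\pr c(P)|\le\sum\omega_i^{\theta/\gamma}|\pr c(P_i)|,\\
\dot P+\gamma Pd=\sum\omega_i'\delta_i+\sum\omega_i(\dot P_i+\gamma P_id).
\end{gather*}
By (\ref{epsi})--(\ref{G2}), the quantity in the lemma is at most $C|\log\nu|\sum\epsilon_i$, which tends to zero.
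\end{proof}

\subsubsection{Entropy balance}
The next lemma contains all that we need from the viscous equations from now on.
\begin{lem}\label{kin}
For each admissible $\psi$ there is a field $\tJ_\psi$ on the rectangle, with $\tJ_\psi^0\ge0$ if $\psi\ge0$, such that
\[
\Big\|\Dv\tJ_\psi-\int f\cL\psi\,dv\Big\|_{L^1}+\|\tJ_\psi-J_\psi\|_{L^2}\to0,\qquad\|\tJ_{\psi_1}\wedge\tJ_{\psi_2}-J_{\psi_1}\wedge J_{\psi_2}\|_{L^1}\to0.
\]
\end{lem}
\begin{proof}
Suppressing $(t,r)$, define
\[
N_\psi(P,u)=\int\psi(u+c(P)s)\chi(s)\,ds,\qquad Q_\psi(P,u)=\int_0^P\partial_uN_\psi(P',u)\,dP'.
\]
We have $((1-s^2)\chi)'=-(\frac\gamma\theta-1)s\chi$. Using this and differentiating in $P$, one checks the first of the identities
\begin{equation}\label{NQ}
Q=\frac{\gamma P}{\theta c(P)}\int s\,\psi(u+c(P)s)\chi\,ds,\qquad\partial_uQ=\frac{\gamma P}{\theta c(P)}\,\partial_cN.
\end{equation}
The second follows from it. In particular $J_\psi=r^2(\rho N,\rho uN+Q)$ at $P=p$. Admissibility gives $|\partial_u^2N|\le C/(1+|u|+c(P))$. Integrating in $P$, we get
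\begin{equation}\label{Qu}
|\partial_uQ|\le\frac{CP}{1+|u|+c(P)}.
\end{equation}

Now take $P$ from Lemma \ref{ghost} and put $R=\sigma-P$, so that $\|R\|_{L^2}=o(\sqrt\nu)$. With $N,Q$ evaluated at $(P,u)$, define
\[
\tJ_\psi=r^2\big(\rho N,\ \rho uN+Q+R\,\partial_uN\big).
\]
The chain rule, (\ref{resc}) and (\ref{NQ}) give
\begin{align*}
r^{-2}\Dv\tJ_\psi={}&\rho\big(N_{\pt\psi}+uN_{\pr\psi}-gN_{\partial_v\psi}\big)+Q_{\pr\psi}+\frac2r(Q+R\,\partial_uN)+R\,\pr(\partial_uN)\\
&+\partial_uQ\,\Big\{\Big(1-\frac\rho{\varrho(P)}\Big)d-\frac{2u}r+\frac\rho{\varrho(P)}\,\frac{\dot P+\gamma Pd}{\gamma P}\Big\}.
\end{align*}
Since $0\le P(1-\rho/\varrho(P))\le P-p$, all terms after the first are bounded by a constant times
\[
P+(P-p)|d|+|\dot P+\gamma Pd|+|R|\big(1+|\pr u|+|\pr c(P)|\big).
\]
This tends to zero in $L^1$ by (\ref{hyp1}) and Lemmas \ref{bony} and \ref{ghost}.

By (\ref{NQ}) and (\ref{Qu}),
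\[
(1+|u|+c)\,\rho\,|N(P,u)-N(p,u)|\le C\rho\,(c(P)^2-c^2)\le C(P-p).
\]
Also $|Q(P,u)-Q(p,u)|\le C(P-p)$. So the first term above differs from $r^{-2}\int f\cL\psi\,dv$ by $O(P-p+\rho c)$. Moreover $\tJ_\psi-J_\psi=O(R')$, where $R'=P-p+|R|$, and the difference of the wedge products is $O(\rho R'+R'^2)$. Since $\|R'\|_{L^2}=o(\sqrt\nu)$ and $\|\rho\|_{L^2}\le\nu^{-1/2}$, the lemma follows.
\end{proof}

\subsection{Compactness arguments}
\subsubsection{The limit equation}
By (\ref{hyp2}) we may assume that $f_n\rightharpoonup F$ as Radon measures on $\Omega\times\R$, that $G_n\to G$, and that $m_n(r,\cdot)\rightharpoonup m(r,\cdot)$ weak* for rational $r$. Let $\psi$ have compact support in $(r,v)$. By Lemma \ref{kin}, the time derivative of $\int\tJ^0_\psi dr$ is bounded, up to an error which tends to zero in $L^1$. Hence $F=F_t\,dt$ with $F_t$ vaguely continuous, and
\begin{equation}\label{unif}
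\int\tJ_\psi^0\,dr\to\int\psi\,dF_t\quad\text{locally uniformly in }t.
\end{equation}
If $\psi\ge0$ is supported in $r_1<r<r_2$, then $\int m_nJ^0_\psi dr$ lies between $m_n(r_1,t)\int J^0_\psi dr$ and $m_n(r_2,t)\int J^0_\psi dr$. By (\ref{unif}) we can pass to the limit in these products. So $g_nf_n\rightharpoonup aF$, where
\begin{equation}\label{vlasov}
\pt F+v\pr F-\partial_v(aF)=0,\qquad Gm(r-,t)\le r^2a\le Gm(r+,t).
\end{equation}
For a.e.\ $t$ we also have
\begin{equation}\label{massF}
F_t((0,r]\times\R)\le m(r+,t)\le6\max\{r^{1/8},r^3\}.
\end{equation}

Let $S$ be the support of $F$. For $X=(t,r)\in\Omega$ let $S_X=\{v:(X,v)\in S\}$. We call $X$ \emph{occupied} if $S_X\ne\emptyset$, and a \emph{crossing point} if $S_X$ has more than one element. An \emph{orbit} is a positive $W^{2,\infty}_{loc}$ function $\Gamma(t)$ with $(t,\Gamma,\Gamma')\in S$ and
\[
Gm(\Gamma-,t)\le-\Gamma^2\Gamma''\le Gm(\Gamma+,t)\quad\text{a.e.}
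\]
Orbits are concave, and their accelerations are locally bounded. Since $m$ is monotone in $r$, a positive $C^1$ limit of orbits is an orbit.

\begin{lem}\label{orbits}
(a) For all $R,T>0$ there is a finite measure $\PP$ on paths defined for $|t|\le T$, with the following properties. Each path consists of orbits in $0<r<R$, separated by times at which it is absent. These orbits begin or end in $|t|<T$ only by tending to $r=0$ or $r=R$. The restriction of $F_t$ to $r<R$ is the distribution of $(\Gamma(t),\Gamma'(t))$ over the paths present at time $t$.

(b) Each point of $S$ lies on an orbit, which can be continued in both directions for all time or until it reaches $r=0$. The time slices of $S$ are the supports of the $F_t$.

(c) If two orbits are distinct on an open time interval and meet at one of its endpoints, then their velocities there are different.
\end{lem}
\begin{proof}
(a) Embed the strip $(0,R)\times\R$ in $\R^3$ by $(r,v)\mapsto\phi(r,v)(1,r,v)$. Choose $\phi>0$ smooth, and so rapidly decaying, with its gradient, at the boundary and at infinity that these are sent to $0$ and the image of the field $(v,-a)$ is bounded. Push $F_t$ forward, and add a mass at rest at $0$ to make the total mass constant. The continuity equation holds for test functions which are constant near $0$, and hence for all by approximation. Now apply Lemma \ref{super}.

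(b) By (a), a positive measure of orbits passes through each neighborhood of a point of $S$. Both claims follow from the local bound on the accelerations and compactness.

(c) Let $q=\Gamma_2-\Gamma_1>0$ on the interval. Since $m(\Gamma_2-,t)\ge m(\Gamma_1+,t)$, we have $q''\le Cq$ near the endpoint. If $q=q'=0$ there, Gronwall's inequality gives $q\le0$ nearby, which is false.
\end{proof}

\subsubsection{A barrier lemma}
Equation (\ref{vlasov}) alone has many solutions in which inward and outward streams pass through each other. To exclude them we use the special shape of $f$. We say that a set $\mathcal V$ of velocities is \emph{negligible near} $X$ if $\iint_O\int_{\mathcal V}(1+|v|)f_n\to0$ for some neighborhood $O$ of $X$. The next lemma says that a fast stream cannot pass through a slow one unless the intermediate velocities are well populated.

Given $X=(t_0,r_0)\in\Omega$, $v_0\in\R$, $V\ne0$ and $\ell>0$, introduce the coordinates
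\[
\hat t=\frac{|V|}\ell(t-t_0),\qquad y=\frac{\operatorname{sgn}V}\ell\big(r-r_0-v_0(t-t_0)\big),\qquad\hat v=\frac{v-v_0}V,
\]
and let $\Pi_k=\{|\hat t|\le k,\ |y|\le k\}$.

\begin{lem}\label{barrier}
For each $\delta'\in(0,\frac14]$ there is $c_0=c_0(\gamma,\delta')>0$ with the following property. Let $0<\delta\le\min\{\delta',\frac1{100}\}$. Suppose that $\Pi_{10}\subset\Omega$, that $\ell g_n\le\delta V^2/100$ on $\Pi_{10}$, and that
\[
\delta\,F\big(\Pi_{10}\times\{|\hat v-1|\le\delta'\}\big)<c_0\,F\big(\Pi_1\times\{|\hat v|\le\delta\}\big).
\]
Then $\{\hat v\ge1+4\delta'\}$ is negligible near $X$.
\end{lem}
\begin{proof}
Formula (\ref{wedge}) and Lemma \ref{kin} are invariant under this affine change of variables. We work in the new variables and drop the hats, so that $|g_n|\le\delta/100$. Put $\mathfrak a=\frac12F(\Pi_1\times\{|v|\le\delta\})$. Following the orbits, we find that $F_t(|y|\le2,|v|\le2\delta)\ge\mathfrak a$ for all $|t|\le10$.

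Let $h$ be smooth and nonincreasing, with $h=1$ on $(-\infty,2]$ and $h=0$ on $[3,\infty)$. Put
\[
\alpha=h\Big(|y|-\frac{t+10}{20}\Big)h\Big(\frac{|v|}\delta-\frac{t+10}{20}\Big),\qquad\beta=C_1\delta\,h(|y|-2)\,h\Big(\frac{3|v-1|}{\delta'}\Big).
\]
For $|t|\le10$, the function $\alpha$ is supported in $|y|\le4$, $|v|\le4\delta$. It satisfies $\cL\alpha\ge0$ and $\int\alpha\,dF_t\ge\mathfrak a$.

The function $f^{1/\lambda}$ is concave in $v$ on its support. Let $|v|\le4\delta$, $|v'-1|\le\delta'$ and $v''\ge1+2\delta'$, and suppose $f(v'')>0$. Since $\frac{v''-v'}{v''-v}\ge\frac{\delta'}2$, concavity gives
\[
(v''-v)f(v)\le(2/\delta')^{\lambda+1}(v''-v')f(v').
\]
By (\ref{wedge}), we can therefore fix $C_1=C_1(\gamma,\delta')$ so that
\begin{equation}\label{comp}
J_\psi\wedge J_\alpha\le J_\psi\wedge J_\beta\quad\text{for all }\psi\ge0\text{ supported in }v\ge1+2\delta'.
\end{equation}

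Define
\[
\Psi(t,y)=\int_y^{10}(\tJ_\alpha^0-\tJ_\beta^0)\,dy'+\int_{-10}^t\int\big((\Dv\tJ_\alpha)_-+|\Dv\tJ_\beta|\big)dy'\,dt'.
\]
Then $\partial_y\Psi=\tJ^0_\beta-\tJ^0_\alpha$ and $\pt\Psi\ge\tJ^1_\alpha-\tJ^1_\beta$. So, for admissible $\psi$ as in (\ref{comp}),
\begin{equation}\label{mono}
\tJ_\psi\cdot\nabla_{t,y}\Psi\ge\tJ_\psi\wedge(\tJ_\beta-\tJ_\alpha)\ge-o(1)\quad\text{in }L^1.
\end{equation}
By hypothesis and Lemma \ref{kin}, both $\|\Dv\tJ_\beta\|_{L^1}$ and $\sup_t\int\tJ^0_\beta dy$ are at most $Cc_0\mathfrak a+o(1)$, and $(\Dv\tJ_\alpha)_-\to0$ in $L^1$. For small $c_0$ and large $n$, (\ref{unif}) gives $\Psi\ge\frac23\mathfrak a$ for $y\le-5$ and $\Psi\le\frac13\mathfrak a$ for $y\ge5$. Choose a smooth nondecreasing $\Theta$ which is $0$ below $\frac13\mathfrak a$ and $1$ above $\frac23\mathfrak a$.

Let $h_1,h_2$ be smooth and nondecreasing. We require that $h_1=0$ on $(-\infty,-1]$ and $h_1'(0)>0$, and that $h_2$ rises from $0$ to $1$ on $[1+3\delta',1+4\delta']$. Put
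\[
\psi_\pm=h_1(\pm t)\,h_1(\pm(y-t))\,h_2(v\pm\delta t/100).
\]
These functions are as in (\ref{comp}), and $\pm\cL\psi_\pm\ge0$. Near $X$ we have $\pm\cL\psi_\pm\ge c_1v$ for $v\ge1+4\delta'$, with $c_1>0$. The fields $\Theta(\Psi)\tJ_{\psi_+}$ and $(1-\Theta(\Psi))\tJ_{\psi_-}$ have compact support in the interior of $\Pi_{10}$. Their divergences integrate to zero. By (\ref{mono}) and Lemma \ref{kin},
\[
\iiint\big(\Theta(\Psi)|\cL\psi_+|+(1-\Theta(\Psi))|\cL\psi_-|\big)f_n\le o(1).
\]
This proves the lemma.
\end{proof}

\begin{cor}\label{fibers}
(a) If $F_{t_0}(|r-r_0|<r_0/20)>0$, then $\{|v|\ge L\}$ is negligible near $(t_0,r_0)$ for some $L$. This applies to every occupied point.

(b) For every occupied $X$, the set $S_X$ is a compact interval.
\end{cor}
\begin{proof}
(a) Choose $R$ with $F_{t_0}(|r-r_0|<r_0/20,\ |v|<R)>0$. Take $v_0=0$, $\ell=r_0/20$, $\delta'=\frac14$ and $\delta=R/|V|$. In the hypothesis of Lemma \ref{barrier}, the left side is $O(V^{-2})$ and the right side is at least a multiple of $|V|^{-1}$. So the lemma applies for large $|V|$ of either sign.

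(b) Suppose $v_0<v_1<v_2$, with $v_0,v_2\in S_X$ and $v_1\notin S_X$. Take $V=v_1-v_0$, then $\delta'$ and $\delta$ small, and then $\ell$ small. The left side of the hypothesis is zero and the right side is positive. The conclusion contradicts $v_2\in S_X$.
\end{proof}

\subsubsection{The limit has a single velocity almost everywhere}
Let $\bar F$ be the projection of $F$ to $\Omega$, and disintegrate $F=\bar F(dX)\,F^X(dv)$. In the next proof we combine the div-curl lemma \cite{Ta} with a level set estimate for nonnegative Jacobians, in the spirit of \cite{Mu,IS}.

\begin{lem}\label{monok}
For $\bar F$-a.e.\ $X$, the measure $F^X$ is a Dirac mass and $X$ is not a crossing point. In particular, the set of crossing points has empty interior.
\end{lem}
\begin{proof}
Let $B_\ell$ be the closed disc of radius $\ell$ about $X$. For $\bar F$-a.e.\ $X$, the point $X$ is occupied, it is a Lebesgue point of $X\mapsto F^X$, and $\ell^{-3}\bar F(B_\ell)\to\infty$ as $\ell\to0$. Fix such an $X$. Taking record values of the last quantity, we find $\ell_j\to0$ such that, for each $k\ge1$ and all large $j$,
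\begin{equation}\label{doub}
\bar F(B_{k\ell_j})\le k^3\bar F(B_{\ell_j}).
\end{equation}

Suppose first that $F^X$ is a Dirac mass at $v_0$. For any $V\ne0$, take $\delta'=\frac14$, $\delta=\frac1{100}$, and let $\ell$ be a fixed multiple of $\ell_j$ with $\Pi_1\supset B_{\ell_j}$. By (\ref{doub}), Lemma \ref{barrier} applies for large $j$. Hence $S_X=\{v_0\}$.

It remains to show that $F^X$ is a Dirac mass. Suppose not. Choose $\psi_1(v),\psi_2(v)\ge0$ in $C_c^\infty$, with positive $F^X$-integrals, and with the support of $\psi_1$ strictly to the right of that of $\psi_2$. By Corollary \ref{fibers}, choose $L$ so that both supports lie in $|v|\le L-3$ and $\{|v|\ge L-2\}$ is negligible near $X$.

\emph{Step 1: blow-up.} Dilate $(t,r)$ about $X$ by $\ell_j^{-1}$ and divide $F$ by $\bar F(B_{\ell_j})$. By (\ref{doub}) and (\ref{vlasov}), a subsequence converges to a nonzero product $\bar F_\infty\otimes F^X$ which is annihilated by $\pt+v\pr$. Then $\bar F_\infty$ is invariant in two directions, so we can normalize it to be Lebesgue measure.

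Rescale $f_n$ and the currents in the same way, and take $n=n(j)$ large enough. We use only countably many admissible functions $\psi=\psi(v)$. Along this diagonal sequence, the errors in Lemma \ref{kin}, the rescaled $\rho c$ and the contribution of $|v|\ge L-2$ still tend to zero. Moreover
\[
J_\psi\rightharpoonup\int(1,v)\psi\,dF^X,\qquad\Dv\tJ_\psi\to0\ \text{ in }L^1_{loc}.
\]
Since $\kappa_n\to0$, we can also arrange that the rescaled density $\hat\rho=\int f\,dv$ lies between $\frac12\rho_*c^{1/\theta}$ and $2\rho_*c^{1/\theta}$, with constants $\rho_*\to\infty$.

For compactly supported $\psi,\bar\psi\ge0$ and a cutoff $\varphi\ge0$, we claim that
\begin{equation}\label{divcurl}
\iint\varphi^2J_\psi\wedge J_{\bar\psi}\to\iint\varphi^2\cdot\iint(v-v')\psi(v)\bar\psi(v')\,dF^XdF^X.
\end{equation}
Apply Lemma \ref{inter} to $\varphi\tJ_\psi$ and $\varphi\tJ_{\bar\psi}$. Their divergences converge weakly as measures. The $r$-primitives of their first components converge uniformly: they are monotone in $r$, and their averages in $r$ are asymptotically equicontinuous in $t$, because $|\tJ_\psi|\le CJ^0_\psi+o(1)$ in $L^1$. So we can pass to the limit in the identity, and (\ref{divcurl}) follows.

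\emph{Step 2: large fluid velocities.} Let $\psi_+(v)$ rise from $0$ to $1$ on $[L-2,L-1]$. Then $\tJ_{\psi_+}\to0$ in $L^1_{loc}$. By (\ref{interineq}), $J_{\psi_+}\wedge J_{\psi_i}\to0$ in $L^1_{loc}$ for $i=1,2$. Where $u>L$, formula (\ref{wedge}) gives $u\hat\rho J^0_{\psi_i}\le CJ_{\psi_+}\wedge J_{\psi_i}$. There we also have $|J_{\psi_i}|\le CuJ^0_{\psi_i}\le C\hat\rho$, since $J^0_{\psi_i}\le C\hat\rho/c$, and $J^0_{\psi_i}=0$ unless $c\ge u-L+3$. With the symmetric argument for $u<-L$, this shows that $J_{\psi_i}\one_{|u|>L}\to0$ in $L^2_{loc}$. Therefore
\begin{equation}\label{hbound}
|\tJ_{\psi_i}|\le Ch+o(1)\ \text{ in }L^2_{loc},\qquad h:=\frac{\hat\rho\,\one_{|u|\le L}}{\max\{1,c\}}.
\end{equation}

\emph{Step 3: an $L^2$ bound.} Fix $\epsilon\in(0,1)$ and let $\epsilon'=\epsilon/100$. Take a finite smooth partition of unity $(\psi^k)$ on $[-L-1,L+1]$, with $\psi^k$ supported in $|v-k\epsilon'|\le\epsilon'$. Then
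\[
\sum_{k\ge l+4}\frac{J_{\psi^k}\wedge J_{\psi^l}}{(k-l)\epsilon'}=\theta\iint\mathcal K(v,v')f(v)f(v')\,dv\,dv',
\]
where $0\le\mathcal K\le\frac32$, and $\mathcal K\ge\frac12$ if $v-v'\ge\epsilon/10$ and $|v|,|v'|\le L+1$. Where $c\ge\epsilon$, the right side is at least $h^2/C$. To see this, restrict $v-u$ and $u-v'$ to $[\frac14,\frac12]\cdot\min\{1,c\}$. By (\ref{divcurl}),
\begin{equation}\label{L2}
\limsup\iint_{B_2}h^2\one_{c\ge\epsilon}\le C,\quad\text{with $C$ independent of $\epsilon$.}
\end{equation}

\emph{Step 4: choice of a level.} If $J_{\psi_1}\wedge J_{\psi_2}\ne0$, then $2c$ is at least the distance between the two supports. If also $|u|\le L$, then $h>c_2\rho_*$ for a fixed $c_2>0$. Fix an integer $k_0$ and put $\mu_k=2^{-k}c_2\rho_*$ for $1\le k\le k_0$. On $\{h>\mu_{k_0}/2\}$ we have $c\ge\epsilon(k_0)$. By (\ref{L2}), eventually
\[
\sum_{k=1}^{k_0}\mu_k\iint_{B_2\cap\{h>\mu_k/2\}}h\le4\iint_{B_2}h^2\one_{h>\mu_{k_0}/2}\le C.
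\]
Let $\mu$ be the level for which the term in this sum is smallest, and let $O=\{\cM(h\one_{B_2})>\mu\}$. By Lemma \ref{maxl}, $\mu^2|O|\le C/k_0$. In particular $|O|\to0$. On $B_1\setminus O$ the product $J_{\psi_1}\wedge J_{\psi_2}$ vanishes a.e.\ unless $|u|>L$. So its integral there tends to zero by Step 2.

Let $Q$ be a Whitney square of $O$ which meets $B_1$. Let $\varphi_Q$ be a cutoff equal to one on $Q$ and supported in the enlarged square $Q^*\subset B_2$. The average of $h$ on $Q^*$ is at most $C\mu$. By (\ref{hbound}) and the bounded overlap of the $Q^*$,
\[
\sum_Q\|\Dv(\varphi_Q\tJ_{\psi_i})\|_{L^1}^2\le C\mu^2|O|+o(1).
\]
Since $J_{\psi_1}\wedge J_{\psi_2}\ge0$, summing (\ref{interineq}) over $Q$ gives
\[
\limsup\iint_{B_1}J_{\psi_1}\wedge J_{\psi_2}\le C/k_0.
\]
For large $k_0$ this contradicts (\ref{divcurl}).
\end{proof}

\subsubsection{Structure of the crossing points}
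Write $s(X,Y)$ for the slope $dr/dt$ of the segment $XY$. Orbits need not be determined by their initial states, so the next lemma requires an argument.

\begin{lem}\label{fan}
Suppose two orbits pass through $X=(t_0,r_0)$, and $Y=(t_1,r_1)$, $t_1\ne t_0$, lies between them. Then $S_Y$ contains a velocity $v$ with $|v-s(X,Y)|\le C|t_1-t_0|$. The constant is locally uniform in $X$, $Y$ and the two velocities at $X$.
\end{lem}
\begin{proof}
By symmetry let $t_1>t_0$. Extend orbits by zero after they reach the origin. Call a point of $S$ with $t\le t_1$ \emph{upper} if some orbit starting from it has $\Gamma(t_1)\ge r_1$, and \emph{lower} if some orbit starting from it has $\Gamma(t_1)\le r_1$. Both sets are closed, and together they cover $S\cap\{t\le t_1\}$. Let $\mathcal B$ be their intersection. By Corollary \ref{fibers}(b), there is a point of $\mathcal B$ between any upper and lower points in the same fiber. In particular $(X,v_0)\in\mathcal B$ for some $v_0$ between the two given velocities.

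By concavity $v_0\ge s(X,Y)$. Let $\Delta$ be the closed triangle bounded by $XY$, by the line of slope $v_0$ through $X$, and by $t=t_1$. Let $\bar g$ bound the accelerations near $\Delta$. A lower orbit from $(X,v_0)$ ends on or below $XY$, so $v_0-s(X,Y)\le\bar g(t_1-t_0)$.

Among the points $(t,r,v)\in\mathcal B$ with $(t,r)\in\Delta$ and $0\le v_0-v\le\bar g(t-t_0)$, take one with the largest $t$. If $t=t_1$, it lies over $Y$ and we are done. Otherwise take an upper and a lower orbit from it, and let $t'\le t_1$ be the last time at which they coincide. By Lemma \ref{orbits}(c), $t'>t$. By concavity the upper orbit stays in $\Delta$, and then so does the lower orbit on $[t,t']$. Hence both velocities at time $t'$ satisfy the constraint. Between them is a point of $\mathcal B$, which contradicts the maximality of $t$.
\end{proof}

\begin{lem}\label{isol}
A crossing point is isolated among the occupied points of its time slice. If two orbits meet at some time, then, as long as both exist, they coincide whenever one of them is at a crossing point.
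\end{lem}
\begin{proof}
Let $X=(t_0,r_0)$ and $[v_0,v_0+8\delta]\subset S_X$, with $\delta>0$. Suppose that an occupied point $(t_0,r)$, $r\ne r_0$, is very close to $X$, and take an orbit through it. Choose $s\in\{v_0+2\delta,v_0+6\delta\}$ at distance at least $2\delta$ from its velocity. Within a time $|r-r_0|/\delta$, forward or backward, the orbit meets the line of slope $s$ through $X$. It does so at a point $Y\ne X$, with a velocity at distance at least $\delta$ from $s$.

Lemma \ref{fan}, applied from $X$, shows that every point near $Y$ carries a velocity within $\delta/4$ of $s$. So the interval $S_Y$ contains $s'=s+\delta/2$ or $s'=s-\delta/2$ in its interior. Lemma \ref{fan}, applied from $Y$, shows that every $Y'$ near $Y$ with $s(Y,Y')$ near $s'$ carries a velocity near $s'$. These $Y'$ form an open set of crossing points. This contradicts Lemma \ref{monok}.

For the second claim, Lemma \ref{fan} shows that all points between the two orbits are occupied. Now use the first claim.
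\end{proof}

\subsection{Proof of Theorem \ref{rigid}}
\emph{Step 1: some orbits reach the origin.} By (\ref{norm}), the bound $\mathcal F_n\le\bar m$ and Lemma \ref{bony}, the measures $f_n$ are tight in $v$ on $[-1,1]\times\bar A$, and $F$ has positive mass there.

Suppose that $F$ is concentrated on $v=0$. Then (\ref{vlasov}) shows that $aF=0$ and that $F_t$ is constant. Corollary \ref{fibers}(a) applies at every point of $[-1,1]\times\bar A$, so $\mathcal F_n\to0$. By (\ref{norm}), $G_n\equiv1$. But $\int m_nJ^0_\psi dr\ge\frac12(\int J^0_\psi dr)^2$ whenever $0\le\psi\le1$. Hence $aF\ne0$, a contradiction.

Our conclusions about $F$ are invariant under $(t,v)\mapsto(-t,-v)$. So we may assume that $F$ charges $\{v<0\}$. By concavity, for large $R$ and $T$, a set of paths of positive $\PP$-measure contains orbits which reach $r=0$ forward in time.

\emph{Step 2: almost every such orbit has crossing points at times increasing to its arrival time.} Suppose that $\Gamma$ arrives at time $t_*$ and has no crossing point on an interval $(t',t_*)$. By Lemma \ref{orbits}(c), no orbit joins or leaves $\Gamma$ during this interval. Near each point of $\Gamma$, Corollary \ref{fibers}(a) gives $\pr m=\int F\,dv$ and $\pt m=-\int vF\,dv$. In such a neighborhood take a cutoff $\phi(r)$ which equals one near $\Gamma$ and vanishes further to the right. For a.e.\ $t$,
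\[
m(\Gamma(t)+,t)=-\int_{\Gamma(t)}^\infty\phi'm\,dr-\int_{r>\Gamma(t)}\phi\,dF_t.
\]
The time derivatives of the two terms on the right are $\int\phi'v\,dF_t$ and, by Lemma \ref{orbits}(a), $-\int\phi'v\,dF_t$. So $m(\Gamma(t)+,t)$ is constant a.e.\ on $(t',t_*)$. By (\ref{massF}) the constant is zero.

On the other hand, (\ref{massF}) shows that $F$ gives no mass to $\{m(r+,t)=0\}$. Thus $\PP$-a.e.\ path has $m(\Gamma(t)+,t)>0$ for a.e.\ $t$ at which it is present. This proves Step 2, for every choice of $R$ and $T$.

\emph{Step 3: conclusion.} Fix an orbit $\Gamma$ which arrives at time $t_*$ and has crossing points at times $t_k\uparrow t_*$. Let $X=(t_1,\Gamma(t_1))$. By Lemmas \ref{isol} and \ref{orbits}(b), the measure $F_{t_1}$ gives positive mass $\mathfrak m$ to $\{r=\Gamma(t_1)\}$. Since $S_X$ is bounded, we may enlarge $R$ so that all orbits through $X$ stay below $R$ on $[t_1,t_*]$. The paths through $X$ have $\PP$-measure $\mathfrak m$.

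Let $\tilde\Gamma$ be a typical one. If it reached the origin at a time $\tilde t<t_*$, then by Step 2 and Lemma \ref{isol} it would coincide with $\Gamma$ at times increasing to $\tilde t$. This would give $\Gamma(\tilde t)=0$, which is false. So $\tilde\Gamma$ exists on $[t_1,t_*)$, and $\tilde\Gamma(t_k)=\Gamma(t_k)\to0$. Hence the mass $\mathfrak m$ converges to the origin as $t\uparrow t_*$. This contradicts (\ref{massF}). \qed

\section{Collapse and dispersal}\label{S5}
We return to (\ref{rad}) under Assumption \ref{A1}. Constants depend only on $p,\nu,M$. To treat solutions with and without a core together, put $r_\xi=W_\xi=0$ if there is no core. Otherwise put
\[
r_\xi=\xi^{1/4}\big(1+\sup_tW\big)^{1/2},\qquad W_\xi=\sup_t\frac12\int_0^{r_\xi}\frac{m^2}{r^2}dr.
\]
Let $H=\int(\rho u^2+K\rho^\gamma)r^2dr$. Since $\rho^\gamma\le C\rho(1+e(\rho))$ and $m$ is monotone in $r$, condition (ii) gives
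\begin{equation}\label{basic}
H\le C(1+E_0^++W),\qquad\int_0^tD\le E_0+W(t),\qquad\frac{m^2}r\le2W.
\end{equation}

\subsection{Mass near the center}
Let $I$ be an open interval with $|I|\le1$ and $\bar I\subset[0,T)$. For $t\in I$ let $\ell(t)=\operatorname{dist}(t,\partial I)$ and
\[
\Lambda(t)=\frac1{\ell(t)}+\sup_{0<h\le\ell(t)/2}\bigg\{\Big(\fint_{t-h}^{t+h}H^2\Big)^{1/2}+\Big(\fint_{t-h}^{t+h}D\Big)^{3/7}\bigg\}.
\]

\begin{lem}\label{morrey}
There is $\epsilon=\epsilon(p,\nu,M)>0$ such that $m^2(r,t)\le r^{1+\epsilon}\Lambda(t)$ for $t\in I$ and $r_\xi<r\le\epsilon$.
\end{lem}
\begin{proof}
At a point $(t,r)$ let $w=m^2/r\le M^2/r$ be the local energy, and let $\tau=r^{5/4}w^{-1/4}$ be the free fall time. Suppose the lemma fails for $\epsilon=1/n$. Then there are solutions and points $(t_0,r_0)$ with $r_0\to0$ and
\[
1\le\Lambda(t_0)\le w_0r_0^{-1/n}.
\]
Put $L=|\log r_0|$. Since $\tau_0w_0\le Cr_0^{1/2}$, we have $L\tau_0\le\ell(t_0)/2$ for large $n$.

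We move to a nearly maximal point, as in doubling arguments \cite{PQS}. With $\omega(t)=(1-|t-t_0|/(L\tau_0))_+$, the function
\[
\frac{m^2(r,t)}r\,\min\big\{(r/r_0)^{3/4},(r/r_0)^{-5}\big\}\,\omega^4(t)
\]
is bounded by (\ref{basic}). Choose $(t_1,r_1)$ where it is at least $w_0$ and at least half its supremum. Put $x=w_1/w_0$ and $y=r_1/r_0$. Then
\begin{equation}\label{xy}
x\ge\omega(t_1)^{-4}\max\{y^{-3/4},y^5\}\ge1,\qquad\frac{\tau_1}{\tau_0}=y^{5/4}x^{-1/4}\le\omega(t_1).
\end{equation}
From $y^5\le M^2/(r_1w_0)$ and $w_0\ge r_0$ we get $r_1\le Cr_0^{2/3}$. Hence $r_1\to0$, every factor $r_0^{-o(1)}$ is at most $r_1^{-o(1)}$, and $r_1^{o(1)}\le w_1\le M^2/r_1$.

Take $m(r_1,t_1)$, $r_1$ and $\tau_1$ as units of mass, length and time, and $t_1$ as the origin of time. Restrict to rescaled times in $(-L/2,L/2)$. There $\omega\ge\frac12\omega(t_1)$ by (\ref{xy}). So the rescaled mass satisfies $m^2\le32\max\{r^{1/4},r^6\}$, which gives (\ref{hyp2}). The rescaled coefficients are $G=1$ and
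\begin{equation}\label{scal}
\kappa_n=Kw_1^{\frac\gamma2-1}r_1^{\frac{6-5\gamma}2},\qquad\nu_n=\nu w_1^{-3/4}r_1^{7/4}.
\end{equation}
Thus
\[
C^{-1}r_1\le\kappa_n\le r_1^{\frac{6-5\gamma}2-o(1)},\qquad C^{-1}r_1^{5/2}\le\nu_n\le r_1^{7/4-o(1)}.
\]
The bounded function $p-K\rho^\gamma$ becomes $O(r_1^3/w_1)=O(\tau_1\nu_n)=o(\nu_n)$. After adding the constant $\nu_n/2$ to $\sigma$, we obtain (\ref{resc}).

By the definition of $\Lambda$ and (\ref{xy}), the rescaled solution satisfies
\begin{align*}
\int H_n^2\,dt&\le\frac{2L\tau_0\Lambda(t_0)^2}{\tau_1w_1^2}\le r_0^{-o(1)}y^{-5/4}x^{-7/4}\le r_1^{-o(1)},\\
\int D_n\,dt&\le\frac{2L\tau_0\Lambda(t_0)^{7/3}}{w_1}\le r_0^{5/4-o(1)}\frac{w_0^{13/12}}x\le\frac{r_0^{1/6-o(1)}}x\le r_1^{1/6-o(1)}.
\end{align*}
So (\ref{hyp1}) holds with $b=\min\{\frac1{16},\frac{6-5\gamma}6\}$. Finally, if there is a core, then $y\ge x^{-4/3}\ge(r_0/(2\sup W))^{4/3}$ and $r_0>r_\xi$. Hence its rescaled radius is $\xi/r_1\le Cr_0^{5/3}\to0$. This contradicts Theorem \ref{rigid}.
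\end{proof}

\subsection{Bound on the total dissipation}
Let $\|h\|=(\fint_I|h\ell/|I||^{9/4})^{4/9}$, a weighted $L^{9/4}$ norm on $I$.
\begin{lem}\label{diss}
We have
\begin{gather}
\|\Lambda\|+\|W\|\le C\Big(\frac1{|I|}+E_0^++W_\xi+\Big(\fint_ID\Big)^{3/7}\Big),\label{Ls}\\
\int_0^tD\le C\Big(1+E_0^++W_\xi+\frac1{T-t}\Big).\label{univ2}
\end{gather}
\end{lem}
\begin{proof}
On the intervals in the definition of $\Lambda(t)$ we have $\ell\ge\ell(t)/2$. Use Lemma \ref{maxl} with exponent $\frac98$ for $(\ell H)^2$, and with exponent $\frac{27}{28}$ for $D$. Together with (\ref{basic}), this gives
\[
\|\Lambda\|\le C\Big(\frac1{|I|}+E_0^++\|W\|+\Big(\fint_ID\Big)^{3/7}\Big)<\infty.
\]
By Lemma \ref{morrey}, for every $\delta\le\epsilon$,
\[
W\le W_\xi+\frac{\delta^\epsilon}{2\epsilon}\Lambda+\frac{M^2}{2\delta}.
\]
Fixing $\delta$ small and absorbing, we obtain (\ref{Ls}).

Let $Z(t)=\int_0^tD$. For $h\le1$ and $t+h<T$, (\ref{basic}) and (\ref{Ls}) give
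\[
Z(t)\le C_1\Big(\frac1h+E_0^++W_\xi+\Big(\frac{Z(t+h)-Z(t)}h\Big)^{3/7}\Big).
\]
Suppose $Z(t)\ge C_2(1+E_0^++W_\xi)$, with $C_2$ large, and take $h=4C_1/Z(t)$. If $t+h<T$, then
\[
Z(t+h)-Z(t)\ge h\Big(\frac{Z(t)}{2C_1}\Big)^{7/3}\ge Z(t).
\]
So $Z$ doubles in time $h$. If $t+8C_1/Z(t)<T$, iteration makes $Z$ infinite before time $T$, contrary to (ii). Hence $Z(t)\le8C_1/(T-t)$. This proves (\ref{univ2}).
\end{proof}

\subsection{Intervals of small dissipation}
By a steady state we mean a density $\bar\rho\ge0$ with finite mass and energies such that
\begin{equation}\label{steady}
p(\bar\rho(r))=\int_r^\infty\frac{\bar m\bar\rho}{s^2}ds,\qquad\bar m(r)=\int_0^r\bar\rho s^2ds.
\end{equation}
By Fubini's theorem it satisfies the virial identity
\begin{equation}\label{virial}
3\int p(\bar\rho)r^2dr=W(\bar\rho).
\end{equation}
The next lemma follows the effective flux method of \cite{Lions,FP}. Lemma \ref{morrey} supplies the compactness at the center.

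\begin{lem}\label{omega}
Consider a sequence of solutions with the same $M$ and $E_0$, with $r_{\xi_n}\to0$ and $W_{\xi_n}\le W_0$. Let $I_n$ be unit intervals with $\int_{I_n}D\to0$, and let $I_n'$ be their middle thirds. Then there is a steady state $\bar\rho$, possibly zero, such that along a subsequence
\[
\limsup\fint_{I_n'}W\le W(\bar\rho)+W_0,\qquad\liminf\fint_{I_n'}U\ge U(\bar\rho).
\]
\end{lem}
\begin{proof}
Translate $I_n'$ to a fixed interval. By (\ref{Ls}) and (ii), the functions $\Lambda$, $H$ and $U$ are bounded in $L^1$ there. Locally in $r>0$, we have $u_n\to0$ in $L^2_tH^1_r$, so $\rho_nu_n$ and $\rho_nu_n^2$ tend to zero in $L^1$. Along a subsequence, $m_n\to\bar m(r)$ a.e., and $p(\rho_n)\rightharpoonup\bar p$ as measures. Lemma \ref{morrey} gives $\bar m(0+)=0$, and also the stated bound on $W$ in terms of $\bar m$. The momentum equation gives $\pr\bar p=-\frac12r^{-4}\pr\bar m^2$. Since $r^2\bar p$ has finite mass, $\bar p=\frac12\int_r^\infty s^{-4}d\bar m^2$. This is a locally bounded function.

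Let $\beta\in C^1$, with $\beta(\rho)$ and $\rho\beta'(\rho)$ bounded, and let $\bar\beta$ be the weak limit of $\beta(\rho_n)$. For a cutoff $\phi(r)$ put $B_n=\int_0^r\phi\beta(\rho_n)ds$. The continuity equation gives $\pt B_n\to0$ in $L^2_tL^\infty_r$, so $B_n$ converges uniformly. Test the momentum equation with $r^{-2}\varphi B_n$, where $\varphi(t,r)$ is a cutoff. Comparing with the equation for $\bar p$, we obtain
\[
p(\rho_n)\beta(\rho_n)\rightharpoonup\bar p\,\bar\beta.
\]
Taking $\beta$ to rise from $0$ to $1$ on $[k,2k]$, with $k\to\infty$, shows that $p(\rho_n)$ is locally equi-integrable. Now take $\beta=\rho/(1+\rho)$. The strictly increasing functions $p$ and $\beta$ have zero covariance under the Young measure of $\rho_n$, so this measure is a Dirac mass. Thus $\rho_n\to\bar\rho$ in $L^1_{loc}$ and $\bar p=p(\bar\rho)$. This is (\ref{steady}). The bound on $U$ follows from Fatou's lemma.
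\end{proof}

\subsection{Proof of Theorem \ref{T1} and Theorem \ref{T2}}
\begin{proof}[Proof of Theorem \ref{T1}]
We claim that there are $T_*,r_*>0$ such that no solution on $[0,T_*)$ has $r_\xi\le r_*$ and $W_\xi\le|E_0|/2$. Otherwise there are such solutions with $T_n\to\infty$ and $r_{\xi_n}\to0$. By (\ref{univ2}), $\int_0^{T_n-1}D$ is bounded. So there are unit intervals $I_n$ with $\int_{I_n}D\to0$. Since $U-W\le E_0$, Lemma \ref{omega} gives a steady state with
\[
U(\bar\rho)-W(\bar\rho)\le E_0+\tfrac12|E_0|<0.
\]
But Assumption \ref{A2} implies $\rho e(\rho)\ge3p(\rho)$, so $U(\bar\rho)\ge W(\bar\rho)$ by (\ref{virial}). This proves the claim.

Without a core, the claim is the first statement of the theorem. With a core, suppose that (\ref{conc}) fails. Then $W\le\frac12|E_0|+M^2/(2\delta)$. For small $\xi$ this gives $r_\xi\le\min\{r_*,\delta\}$ and $W_\xi\le|E_0|/2$, which contradicts the claim.
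\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Estimate (\ref{univ}) is (\ref{univ2}) without a core. Now let $p=K\rho^\gamma$. A nonzero steady state is positive on an interval $(0,a)$, with $a\le\infty$, and vanishes beyond it. By (\ref{steady}), $\frac\gamma{\gamma-1}K\bar\rho^{\gamma-1}=\int_r^a\bar ms^{-2}ds$ on $(0,a)$. Integrating against $\bar\rho r^2dr$ and using (\ref{virial}), we get
\[
\frac\gamma{3(\gamma-1)}W(\bar\rho)=\int_0^a\frac{\bar m^2}{s^2}ds\le2W(\bar\rho).
\]
This is impossible for $\gamma<\frac65$. So the only steady state is zero.

If $T=\infty$, then $D\in L^1(0,\infty)$ by (\ref{univ}). Lemma \ref{omega} applies to every sequence of unit intervals tending to infinity, and gives $\int_t^{t+1}W\to0$. Let $\phi$ be a cutoff equal to one on $[0,R]$ and zero beyond $2R$. Then
\[
\int\phi\rho r^2dr\le(4RW)^{1/2},\qquad\Big|\frac d{dt}\int\phi\rho r^2dr\Big|\le C_RD^{1/2}.
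\]
Hence $m(R,t)\to0$. Finally, (\ref{basic}) gives $\int_0^\infty D\le E_0$. The left side is positive, since $m$ is not constant in time. So $E_0>0$.
\end{proof}

\appendix
\section{Tools from analysis}
The first lemma is a form of the interaction functional of Bony \cite{Bo}.
\begin{lem}\label{inter}
Let $I,J$ be compactly supported fields on $\R^2$, with $I^0,J^0\in L^\infty_tL^2_r$, $I^1,J^1\in L^1_tL^2_r$ and $\Dv I,\Dv J\in L^1$. Then
\[
\iint I\wedge J\,dr\,dt=\int\iint_{r<r'}\big(\Dv I(t,r)\,J^0(t,r')+I^0(t,r)\Dv J(t,r')\big)dr\,dr'\,dt.
\]
If $I^0,J^0\ge0$, then
\begin{equation}\label{interineq}
\Big|\iint I\wedge J\Big|\le2\|\Dv I\|_{L^1}\|\Dv J\|_{L^1}.
\end{equation}
\end{lem}
\begin{proof}
Mollify in $r$ and differentiate $\iint_{r<r'}I^0(t,r)J^0(t,r')\,dr\,dr'$ in $t$. For (\ref{interineq}), use $\int I^0dr\le\|\Dv I\|_{L^1}$ and the same bound for $J$.
\end{proof}

\begin{lem}[Superposition principle]\label{super}\cite[Theorem 8.2.1]{AGS}
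Let $\mu_t$, $|t|\le T$, be a narrowly continuous family of probability measures on $\R^N$. Suppose it solves $\pt\mu+\dv(\boldsymbol b\mu)=0$ for a bounded Borel field $\boldsymbol b$. Then there is a probability measure on the absolutely continuous integral curves of $\boldsymbol b$ whose marginal at each time $t$ is $\mu_t$.
\end{lem}

\begin{lem}[Maximal functions]\label{maxl}\cite[Chapters I and VI]{St}
Let $\cM$ be the Hardy-Littlewood maximal operator, and let $h\ge0$ be integrable. Then $\|\cM h\|_{L^q}\le C_q\|h\|_{L^q}$ for $q>1$, and
\[
\mu\,|\{\cM h>\mu\}|\le C\int_{h>\mu/2}h\qquad(\mu>0).
\]
Consequently, $\fint_I(\cM(h\one_I))^q\le C_q(\fint_Ih)^q$ for an interval $I$ and $0<q<1$. The open set $\{\cM h>\mu\}$ is a union of non-overlapping Whitney cubes $Q$, whose enlargements $Q^*=\frac98Q$ have bounded overlap and satisfy $\fint_{Q^*}h\le C\mu$.
\end{lem}

\end{document}
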